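\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\renewcommand{\Re}{{\rm Re}}
\renewcommand{\Im}{{\rm Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\half}{{\textstyle\frac12}}

\begin{document}
\title{On the resonances of three-dimensional Schottky manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jakobson and Naud conjectured that the essential spectral gap of a convex co-compact hyperbolic surface is $\delta/2$, where $\delta$ is the dimension of the limit set. We show that the same statement is false in dimension three: there are Zariski dense Schottky groups, arbitrarily close to Fuchsian ones, with $\delta<1$ and infinitely many resonances in $\{\Re(s)>3/5-\epsilon\}$. For these groups the error term in the lattice point counting problem is exponentially larger than the square root of the main term.
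\end{abstract}
\maketitle

\section{Introduction}
\noindent
On a non compact manifold, the rate at which waves leave a bounded region is governed by the resonances of the Laplacian. We are concerned here with hyperbolic manifolds, mainly of dimension three. Let $\Lambda$ be a torsion free, non-elementary, convex co-compact group of orientation preserving isometries of $\HH^n$, such that $X=\Lambda\backslash\HH^n$ has infinite volume. We write $\delta=\delta(\Lambda)$ for the Hausdorff dimension of its limit set, which coincides with its critical exponent. The main examples for us are the {\it Schottky groups}, whose generators pair finitely many disjoint closed round discs of the Riemann sphere.

\bigskip\noindent
By a theorem of Mazzeo and Melrose \cite{MM}, the resolvent
$$R(s)=\left(\Delta_X-s(n-1-s)\right)^{-1}:C_0^\infty(X)\rightarrow C^\infty(X)$$
continues meromorphically from $\{\Re(s)>\frac{n-1}{2}\}$ to $\C$. Its poles are the {\it resonances}, and they form a set ${\mathcal R}_X$ whose rightmost point is $\delta$. High frequency decay is measured by the essential spectral gap
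$$G(\Lambda):=\inf\left\{\sigma\ :\ {\mathcal R}_X\cap\{\Re(s)\geq\sigma\}\ \textrm{is finite}\right\}.$$
For $n=2$, Jakobson and Naud \cite{JN} predicted its value.
\begin{conj}\label{conj}
For every $\Lambda$ as above, $G(\Lambda)=\delta/2$.
\end{conj}
\noindent
The reasoning behind this prediction is square root cancellation in sums over closed geodesics, and it makes no use of the dimension. For every $n$, the value $\delta/2$ is the one that corresponds to the best possible fractal uncertainty principle, see Dyatlov and Zahl \cite{DZ}. It is also the correct value for a co-compact Fuchsian group acting on $\HH^3$, where $\delta=1$ and $G=\half$.

Most of the known results are upper bounds. For surfaces, $G<\delta$ is due to Naud \cite{Naud} and $G<\half$ to Bourgain and Dyatlov \cite{BD}. Cohen and Dyatlov \cite{CD} have recently obtained an explicit gap for $\delta$ near $\half$, and Calder\'on, Magee and Naud \cite{CMN} reach the line $\delta/2$ at bounded frequencies for random covers. For higher dimensions we refer to \cite{Stoyanov,BLT,Cohen,Tao,JZZ}. The known lower bounds are all on the left of $\delta/2$. Guillarmou and Naud \cite{GN} proved $G\geq-\delta^2$ for Schottky manifolds. For surfaces, it is shown in \cite{JN} that $G\geq\delta/2-\delta^2$ when $\delta\leq\half$, and that $G\geq \delta/2-1/4$ for subgroups of arithmetic groups when $\delta>\half$. We have found no example with $G>\delta/2$ in the literature. Our main result gives such examples for $n=3$.

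\begin{thm}\label{main}
Let $\Lambda_0\subset{\rm PSL}_2(\Z)$ be a torsion free convex co-compact group of dimension $\delta_0\in(\frac78,1)$, and let $\epsilon>0$. There exist Zariski dense Schottky groups $\Lambda^{(q)}\subset{\rm PSL}_2(\C)$, $q\geq1$, containing $\Lambda_0$, such that
$$\delta(\Lambda^{(q)})\leq\delta_0+\epsilon\qquad\textrm{and}\qquad G(\Lambda^{(q)})\geq\frac{4\delta_0-1}{5}-\epsilon .$$
As $q\rightarrow\infty$, their generators converge to those of a Fuchsian Schottky group.
\end{thm}
\noindent
By a theorem of Lewis Bowen \cite{Bowen}, the dimensions of the free convex co-compact subgroups of ${\rm PSL}_2(\Z)$ are dense in $(0,1)$. We therefore get Schottky manifolds with
$$\delta/2<\half\qquad\textrm{and}\qquad G\geq{\textstyle\frac35}-\epsilon,$$
and {\it Conjecture \ref{conj} is false in dimension three}. A Fuchsian Schottky group acting on $\HH^3$ has $G\leq\half$, because its zeta function is a product of integer shifts of that of the surface. Since these groups realize every $\delta\in(0,1)$, the gap is not a function of $\delta$ at all. It is not even upper semicontinuous on Schottky space.

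The same manifolds behave unexpectedly in the lattice point counting problem. Set
$$N(T;z,z'):=\#\{\gamma\in\Lambda\ :\ {\rm d}(z,\gamma z')\leq T\},$$
which grows like $e^{\delta T}$. For surfaces it is suggested in \cite{JN} that the error term should be $O(e^{(\delta/2+\epsilon)T})$, once the contributions of some resonances have been removed. In dimension three we have the following.
\begin{thm}\label{lattice}
Let $\Lambda$ be one of the groups $\Lambda^{(q)}$. For almost every $(z,z')\in\HH^3\times\HH^3$, for any finite family of polynomials $Q_j$ and exponents $\delta_j\in\C$, and for all $\rho<\frac{4\delta_0-1}{5}-\epsilon$,
$$N(T;z,z')-\sum_jQ_j(T)e^{\delta_jT}=\Omega(e^{\rho T}).$$
\end{thm}
\noindent
Here $\Omega$ is the negation of $O$. In \S2 we explain where the exponent comes from and we construct a family of groups. Theorem \ref{main} is proved in \S3. Two ingredients are taken from \cite{JN}: an approximate trace formula, and the use of arithmetic multiplicities in a mean square bound (see also \cite{LS}). The geometry involves two orthogonal circles, and orthogonality is a known obstruction to the fractal uncertainty principle in higher dimensions \cite{BLT,Cohen}. The new point is that a Fourier multiplier in the parameters of the family extracts from the trace formula a high power of a single arithmetic Dirichlet series. Theorem \ref{lattice} is deduced in \S4.

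\bigskip
Let us be clear about the limits of the result. It does not decide Conjecture \ref{conj} for surfaces. The family of groups is explicit, but the counterexamples within it are provided by Baire's theorem. We do not know the exact value of their gap.

\section{Necklace groups and heuristics on the counterexample}
We start with an informal computation, which plays no role in the proofs. Write $s=\sigma+it$. Consider closed geodesics which alternate between a word $\gamma_j\in\Lambda_0$ and a large power $g^m$ of a loxodromic element with rational fixed points. Let $z$ be the multiplier of $g^m$, which is small. To a first approximation $g^m$ has rank one, so the trace of the whole word factors into integers $b(\gamma_j)$. Summing $e^{-s\ell}$ over geodesics with $k$ alternations then gives $(|z|^sD(s))^k$, where $D(s)=\sum|b(\gamma)|^{-2s}$. About $t^{2\delta_0}$ elements share the integer values up to $t$, and this makes $|D(s)|$ as large as $t^{2\delta_0-1/2-2\sigma}$. Resonances should appear where $|z|^\sigma|D(s)|$ exceeds one.

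The approximation is legitimate as long as the error in the length is below $1/t$. If $z$ is real, this error has order $|z|$. We must take $|z|\approx t^{-1}$, and the threshold is $\sigma=(4\delta_0-1)/6$, which is less than $\delta_0/2$. If $z$ is purely imaginary, the first order error affects only the argument of the trace. We can then take $|z|\approx t^{-1/2}$, and the threshold moves to $(4\delta_0-1)/5$.

\bigskip
We now build groups in which these geodesics can be told apart from all the others. Fix $\Lambda_0$, a number $0<\epsilon<1-\delta_0$, and an integer $k\geq3$. Let $\DD_r=\{|z|\leq r\}$. The group $\Lambda_0$ is a Schottky group, with discs symmetric about the real line \cite[Chapter 15]{Borthwick}. Choose $F^\pm\in{\rm SL}_2(\Z)$ sending $0$ to two distinct rational points outside these discs. Then choose $r\leq\frac1{10}$ so small that $F^\pm(\DD_r)$ are disjoint from each other and from the Schottky discs.

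We say that $W=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in{\rm SL}_2(\C)$ is {\it escaping} if $W(\DD_r)\cap\DD_r=\emptyset$. In that case $|az+b|>r|cz+d|$ on $\DD_r$. Hence $az+b$ has no zero there and $|cz+d|<2|b|/r$, so that
\begin{equation}\label{escape}
r|a|<|b|,\qquad |b|\leq\Vert W\Vert\leq C_r|b|.
\end{equation}
For $\gamma\in\Lambda_0$, the integer matrix $W_\gamma:=(F^-)^{-1}\gamma F^+$ is escaping. We denote its upper right entry by $b(\gamma)$. It is a non-zero integer, defined up to sign.

The parameters of the construction are an angle $\theta\in\R$ and a point
$$\tau=(\tau_0,\tau_1,\ldots,\tau_k)\in\T:=(\tau_*,\tau_*+1)\times(2,3)^k,$$
where $\tau_*$ is large. We also allow complex $\tau$, in the polydiscs of radius one centered on $\T$. Set
$$\kappa=e^{-\tau_0},\qquad J=\begin{pmatrix}0&-\kappa^{1/2}\\ \kappa^{-1/2}&0\end{pmatrix},$$
and take $\tau_*$ large enough that $|\kappa|<r^2/2$ on all these polydiscs. To each vertex $v=1,\ldots,2k$ of a cycle we attach a Schottky group $H_v$ and two M\"obius maps $F_v^\pm$.
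\begin{itemize}
\item For odd $v$, we take $H_v=\Lambda_0$ and $F_v^\pm=F^\pm$.
\item For $v=2j$, the group $H_v$ is generated by $g_j(z)=e^{\tau_j+i\theta}z$, and
$$F_v^-(z)=1+z,\qquad F_v^+(z)=\frac{e^{\tau_j/4}}{1-z}.$$
\end{itemize}
In the second case the Schottky discs are $\{|z|\leq e^{-\Re(\tau_j)/2}\}$ and $\{|z|\geq e^{\Re(\tau_j)/2}\}$. Since $\Re(\tau_j)>1$ and $r\leq\frac1{10}$, the discs $F_v^\pm(\DD_r)$ are again disjoint from them and from each other. With $F_{2k+1}^-=F_1^-$, put
$$\beta_v=F_v^+J(F_{v+1}^-)^{-1},\qquad C_1=1,\qquad C_{v+1}=C_v\beta_v.$$
The {\it necklace group} $\Lambda(\tau,\theta)$ is generated by $C_{2k+1}$ and the groups $C_vH_vC_v^{-1}$, $1\leq v\leq 2k$.

This is a Schottky group. Indeed, let $\Pi_v^\pm=F_v^\pm(\DD_{\sqrt{|\kappa|}})$. The map $\beta_v$ sends the exterior of $\Pi_{v+1}^-$ onto the interior of $\Pi_v^+$. The images under $C_v$ of the Schottky discs of $H_v$, for $1\leq v\leq 2k$, together with $\Pi_1^-$ and $C_{2k}(\Pi_{2k}^+)$, are thus pairwise disjoint, and $C_{2k+1}$ pairs the last two. For $\tau\in\T$ and $\theta=0$ the group is Fuchsian. For $\theta\notin\pi\Z$ it is non-elementary and has a non-real multiplier, so it preserves no circle and is Zariski dense.

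As an abstract group, $\Lambda(\tau,\theta)$ is the fundamental group of the cycle with a bouquet of circles attached at each vertex. A non-trivial conjugacy class either comes from some $H_v$, and then we set $N=0$, or corresponds to a reduced closed path which crosses $N\geq2$ edges of the cycle. In the latter case its elements are conjugate in ${\rm PSL}_2(\C)$ to
\begin{equation}\label{word}
W_1JW_2J\cdots W_NJ,\qquad W_i=(F_v^{\alpha})^{-1}hF_v^{\alpha'}.
\end{equation}
Here $v$ is the $i$-th vertex visited, $\alpha,\alpha'\in\{\pm\}$ are the sides of arrival and departure, and $h\in H_v$, with $h\neq1$ if $\alpha=\alpha'$. All the $W_i$ are escaping. For a given class, we write $\mu=e^{-\ell-i\vartheta}$ for the multiplier at the attracting fixed point. Thus $\ell$ is the length of the closed geodesic, and we regard $\ell$ and $\vartheta$ as functions of $\tau$.

\begin{lem}\label{lengths}
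If $\tau_*$ is large enough, the following holds for all $\tau\in\T$ and $\theta\in\R$.
\begin{enumerate}
\item For every class and every multi-index $\alpha\neq0$, we have $|\partial_\tau^\alpha\ell|+|\partial_\tau^\alpha\vartheta|\leq C_\alpha\ell$.
\item For the class \eqref{word}, let $b_i$ be the upper right entry of $W_i$. Then
$$\ell=N\tau_0+2\sum_{i=1}^N\log|b_i|+E,\qquad |\partial_{\tau_j}E|\leq\frac{N}{100k}\quad(0\leq j\leq k).$$
\item We have $\delta(\Lambda(\tau,\theta))\leq\delta_0+\epsilon<1$.
\end{enumerate}
\end{lem}
\noindent{\it Proof}. On the unit polydisc centered at $\tau$, the function $\ell+i\vartheta$ is holomorphic with positive real part. Harnack's inequality and Cauchy's estimates give (1).

If $W$ is escaping, the map $JW$ sends $\DD_r$ into $\DD_{|\kappa|/r}$, and its derivative is $\kappa(az+b)^{-2}$. By the chain rule along the orbit of the attracting fixed point,
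$$e^{-\ell}=\prod_{i=1}^N|\kappa|\,|a_ix_i+b_i|^{-2},\qquad |x_i|\leq|\kappa|/r .$$
By \eqref{escape}, $|a_ix_i/b_i|\leq|\kappa|/r^2\leq\half$. So the function $E=\ell-N\Re(\tau_0)-2\sum\log|b_i|$ is bounded by $4N|\kappa|/r^2$. It is pluriharmonic on the polydisc, and (2) follows from the gradient estimate for harmonic functions.

Finally let $s=\delta_0+\epsilon$. By \eqref{escape}, the sum of $|b|^{-2s}$ over all the matrices $W_i$ that can occur at a given vertex is bounded, uniformly in $\tau$ and $\theta$. The sum of $e^{-s\ell}$ over the classes with $N$ crossings is therefore at most $2k(C\kappa^s)^N$. The classes with $N=0$ contribute a finite amount. For large $\tau_*$ the full sum converges, and (3) follows from the prime geodesic theorem \cite{Perry}, according to which the number of classes with $\ell\leq T$ is asymptotic to $e^{\delta T}/\delta T$. $\square$

\section{Proof of the main result}
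We fix $\tau_*$ as in Lemma \ref{lengths}. We also fix $\varphi\in C_0^\infty((-1,1))$, with $\varphi\geq0$ and $\varphi=1$ on $[-\half,\half]$. For $\rho<2$ and $Y>0$, let ${\mathcal C}(\rho,Y)$ be the polygonal contour
$$\rho-i\infty\ \to\ \rho-iY\ \to\ 2-iY\ \to\ 2+iY\ \to\ \rho+iY\ \to\ \rho+i\infty .$$
The letter $B$ stands for an integer that can be taken as large as we wish.

\subsection{An approximate trace formula}
The Selberg zeta function of a Schottky group $\Lambda\subset{\rm PSL}_2(\C)$ is defined for $\Re(s)>\delta$ by a product over primitive conjugacy classes,
$$Z_\Lambda(s)=\prod_{[\gamma]}\ \prod_{a,b\geq0}\left(1-\mu^a\overline{\mu}^{\,b}e^{-s\ell}\right).$$
We use two facts about it. By Guillop\'e, Lin and Zworski \cite{GLZ}, it extends to an entire function, and $|Z_\Lambda(s)|\leq C\exp(C|s|^\delta)$ in each vertical strip. By Patterson and Perry \cite{PP}, see also \cite{BO}, its non-real zeros are the non-real resonances. Set
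$$S(t,T):=\sum_{[\gamma]}\frac{e^{-it\ell}\,\varphi(\ell-T)}{n(\gamma)\,|1-\mu|^2},$$
where the sum now runs over all non-trivial classes, and $\gamma$ is the $n(\gamma)$-th power of a primitive element. The next statement is a version of \cite[Proposition 3.1]{JN}.

\begin{propo}\label{trace}
Assume that $\delta(\Lambda)<1$, $0<\rho<1$ and $G(\Lambda)<\rho$. For each $K_1>0$ there is an integer $M$ such that
\begin{equation}\label{hyp}
|S(t,T)|\leq M\,t\,e^{\rho T}\qquad\textrm{for all } t\geq M,\quad 3\leq T\leq K_1\log t .
\end{equation}
\end{propo}
\noindent{\it Proof}. For $\Re(w)>\delta$ we have $Z_\Lambda'(w)/Z_\Lambda(w)=\sum\ell e^{-w\ell}n(\gamma)^{-1}|1-\mu|^{-2}$. By Fourier inversion,
$$S(t,T)=\frac1{2i\pi}\int_{\Re(w)=2}\frac{Z_\Lambda'(w)}{Z_\Lambda(w)}\Psi(w)\,dw,\qquad \Psi(w)=\int e^{(w-it)x}\varphi(x-T)\frac{dx}{x}.$$
Integration by parts gives $|\Psi(w)|\leq C_Be^{T\Re(w)}(1+|\Im(w)-t|)^{-B}$ for $0\leq\Re(w)\leq2$. Choose $\rho'$ strictly between $G(\Lambda)$ and $\rho$. For large $|y|$, the function $Z_\Lambda$ has no zero in the disc of center $2+iy$ and radius $2-\rho'$. On that disc $\log|Z_\Lambda|\leq C|y|$, and $\log Z_\Lambda$ is bounded at the center. The Borel--Carath\'eodory inequality yields $|Z_\Lambda'(w)/Z_\Lambda(w)|\leq C|w|$ for $\rho\leq\Re(w)\leq2$ and $|\Im(w)|\geq Y$, if $Y$ is large. We move the contour to ${\mathcal C}(\rho,Y)$. The two half-lines contribute $O(te^{\rho T})$, and the bounded part contributes $O(t^{-B}e^{2T})=O(1)$. $\square$

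\subsection{Facts on an arithmetic Dirichlet series}
Set
$$D(s):=\sum_{\gamma\in\Lambda_0}|b(\gamma)|^{-2s}.$$
By \eqref{escape}, $|b(\gamma)|^2$ is comparable to $e^{{\rm d}(i,\gamma i)}$, so the abscissa of convergence of $D$ is $\delta_0$. We first need an a priori estimate.

\begin{lem}\label{apriori}
The function $D$ extends holomorphically to $\{\Re(s)>\half\}\setminus(\half,1]$. For each $\rho>\half$, we have $|D(s)|\leq C|\Im(s)|^{1/2}$ when $\rho\leq\Re(s)\leq2$ and $|\Im(s)|\geq1$.
\end{lem}
\noindent{\it Proof}. We work in the upper half-plane $\HH^2$, with $\rho\leq\Re(s)\leq2$. Let $P(z)=\Im(-1/z)$. Let $\chi$ be smooth, equal to $0$ on $[0,r/2]$ and to $1$ on $[r,\infty)$, and set
$$e_s(z)=\chi(|z|)P(z)^s,\qquad f_s=(\Delta-s(1-s))e_s .$$
Then $e_s\in L^2(\HH^2)$. The function $f_s$ is supported in $\{r/2\leq|z|\leq r\}$ and satisfies $|f_s(z)|\leq C|s|\,\Im(z)^{\Re(s)+1}$, so $\Vert f_s\Vert_{L^2}\leq C|s|$. Hence $e_s=R_{\HH^2}(s)f_s$. The hypergeometric formula for the kernel $g_s$ of $R_{\HH^2}(s)$, see \cite[Chapter 4]{Borthwick}, shows that as $y\rightarrow0$,
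$$g_s(iy,w)\sim c(s)^{-1}y^sP(w)^s,\qquad c(s)=2\sqrt\pi\,\frac{\Gamma(s+\half)}{\Gamma(s)},$$
uniformly for $|w|\geq r$.

Let $W$ be real and escaping. We have
$$e_s(W^{-1}(iy))=\int g_s(iy,Wz)f_s(z)\,d{\rm vol}(z).$$
For small $y$, the left side equals $y^s|diy-b|^{-2s}$. Dividing by $y^s$ and letting $y\rightarrow0$, we get
$$\int f_s(z)\,e_s(Wz)\,d{\rm vol}(z)=\int f_s(z)P(Wz)^s\,d{\rm vol}(z)=c(s)|b|^{-2s}.$$
The functions $f_s^\pm=f_s\circ(F^\pm)^{-1}$ are supported in the Schottky fundamental domain of $\Lambda_0$, so they define functions on $X_0=\Lambda_0\backslash\HH^2$. Unfolding gives, for $\Re(s)>1$,
$$\int_{X_0}f_s^+\,R_{X_0}(s)f_s^-\,d{\rm vol}=\sum_{\gamma\in\Lambda_0}\int f_s(z)\,e_s(W_\gamma z)\,d{\rm vol}(z)=c(s)D(s).$$
The left side is holomorphic as long as $s(1-s)\notin[0,\infty)$. By the spectral theorem it is $O(|s|^2/|\Im(s(1-s))|)$. Since $|c(s)|\asymp|s|^{1/2}$, the lemma follows. $\square$

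\bigskip
For $j\geq1$ and $\bg=(\gamma_1,\ldots,\gamma_j)\in\Lambda_0^j$, put $x(\bg)=2\log|b(\gamma_1)\cdots b(\gamma_j)|\geq0$, and
$$\Sigma_j(t,U):=\sum_{\bg\in\Lambda_0^j}e^{-itx(\bg)}\varphi(x(\bg)-U).$$
Let $\Phi(w)=\int e^{wx}\varphi(x)\,dx$, which decreases rapidly in vertical strips. Then
\begin{equation}\label{mellin}
\Sigma_j(t,U)=\frac1{2i\pi}\int_{\Re(w)=2}D(w)^j\,\Phi(w-it)\,e^{(w-it)U}dw .
\end{equation}
Arithmeticity enters only through the following lower bound.

\begin{propo}\label{growth}
Let $\half<\sigma<1$ and $\nu\geq0$. If $D(\sigma+it)=O(|t|^\nu)$ as $|t|\rightarrow\infty$, then
$$\nu\geq2\delta_0-\half-2\sigma .$$
\end{propo}
\noindent{\it Proof}. Let $U$ be large and $R=C_0e^{U/2}$. We move the contour in \eqref{mellin} to ${\mathcal C}(\sigma,1)$, which is allowed by Lemma \ref{apriori}. For $t\in[R,2R]$ this gives
$$\Sigma_1(t,U)=O\left(R^\nu e^{\sigma U}+R^{-B}e^{2U}\right)=O\left(e^{(\nu/2+\sigma)U}\right).$$
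On the other hand $\Sigma_1(t,U)=\sum_nA_nn^{-2it}$, where $n$ runs over the integers up to $e^{(U+1)/2}$, and
$$A_n=\varphi(2\log n-U)\,\#\{\gamma\in\Lambda_0\ :\ |b(\gamma)|=n\}.$$
The mean value theorem for Dirichlet polynomials \cite{MV} states that
$$\int_R^{2R}|\Sigma_1(t,U)|^2dt=\left(R+O(e^{U/2})\right)\sum_nA_n^2 .$$
For $C_0$ large we obtain $\sum A_n^2=O(e^{(\nu+2\sigma)U})$. By the Cauchy--Schwarz inequality, $\sum A_n=O(e^{(1/4+\nu/2+\sigma)U})$. Thus $D(s)$ converges for $\Re(s)>1/4+\nu/2+\sigma$, and this number is at least $\delta_0$. $\square$

\subsection{Isolating a family of closed geodesics}
For $\bg\in\Lambda_0^k$ and $\bm=(m_1,\ldots,m_k)\in\Z^k$, consider the path which goes once around the necklace, and reads $\gamma_j$ at the vertex $2j-1$ and $g_j^{m_j}$ at the vertex $2j$. Its matrix \eqref{word} is
\begin{equation}\label{loop}
{\mathcal W}(\bg,\bm)=\prod_{j=1}^kW_{\gamma_j}JV_jJ,\qquad V_j=u_j\left[\begin{pmatrix}0&1\\0&0\end{pmatrix}+u_j^{-2}\begin{pmatrix}1&-1\\-1&1\end{pmatrix}\right],
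\end{equation}
where $u_j^2=e^{(m_j+1/4)\tau_j+im_j\theta}$. Indeed $(F_{2j}^-)^{-1}g_j^{m_j}F_{2j}^+$ is the map $z\mapsto u_j^2/(1-z)-1$. The corresponding classes are primitive and pairwise distinct, and together with their inverses they are all the paths with $N=2k$ that wind around the cycle. We call these classes and their inverses the {\it loops of type} $\bm$. They can be recognized from the gradient of their length. Set
$$\xi(\bm)=\left(2k,\ m_1+{\textstyle\frac14},\ \ldots,\ m_k+{\textstyle\frac14}\right)\in\R^{k+1}.$$

\begin{lem}\label{gap}
There is $m_*\geq1$ such that, if all $m_j\geq m_*$ and $\tau\in\T$, then
$$\Vert\nabla_\tau\ell-\xi(\bm)\Vert_\infty\leq{\textstyle\frac1{20}}$$
for the loops of type $\bm$, and $\Vert\nabla_\tau\ell-\xi(\bm)\Vert_\infty\geq\frac14$ for all other classes.
\end{lem}
\noindent{\it Proof}. The entries $b_i$ do not depend on $\tau_0$. By Lemma \ref{lengths}, $|\partial_{\tau_0}\ell-N|\leq N/100k$, and this is also true when $N=0$. This settles the classes with $N\neq2k$.

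A closed path with $N=2k$ which does not wind around the cycle stays within $k+1$ consecutive vertices. As $k\geq3$, it misses some vertex $2j$, and then $\partial_{\tau_j}\ell=0$.

It remains to consider a loop of some type $\bm'$. The upper right entry of $V_j$ is $u_j-u_j^{-1}$, and
$$\partial_{\tau_j}\,2\log|u_j-u_j^{-1}|=|m_j'+{\textstyle\frac14}|\left(1+O\big(e^{-2|m_j'+1/4|}\big)\right).$$
So $\partial_{\tau_j}\ell$ is within $\frac1{25}$ of $|m_j'+\frac14|$ when $|m_j'|$ exceeds a certain constant, and it is bounded otherwise. The numbers $|m+\frac14|$, $m\in\Z$, are at least $\half$ apart from each other, and the lemma follows. $\square$

\bigskip
We write $S_\tau$ for the sum $S$ attached to $\Lambda(\tau,\theta)$, with $\theta$ fixed. The next proposition shows that a bound on $S_\tau$ for an open set of parameters passes to the loops of each type.

\begin{propo}\label{filter}
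Let $\rho>0$. Assume that $S_\tau$ satisfies \eqref{hyp}, with the same constants, for all $\tau$ in a neighborhood of $\tau^\circ\in\T$. Let $\ell^*=2\log|{\rm Tr}\,{\mathcal W}(\bg,\bm)|$, computed at $\tau^\circ$. Then for $t$ large, $3\leq T\leq K_1\log t$ and $m_1,\ldots,m_k\geq m_*$, we have uniformly
$$\sum_{\bg\in\Lambda_0^k}e^{-it\ell^*}\varphi(\ell^*-T)=O(te^{\rho T}).$$
\end{propo}
\noindent{\it Proof}. Choose $\psi\in C_0^\infty(\R^{k+1})$ equal to $1$ for $\Vert\xi\Vert_\infty\leq\frac1{10}$ and to $0$ for $\Vert\xi\Vert_\infty\geq\frac15$. Write $\psi(\xi)=\int{\mathcal K}(y)e^{-iy\cdot\xi}dy$, with ${\mathcal K}$ in the Schwartz class, and set
$$I:=\int_{|y|\leq t^{1/4}}{\mathcal K}(y)\,e^{iy\cdot\xi(\bm)}\,S_{\tau^\circ+y/t}(t,T)\,dy .$$
By assumption $I=O(te^{\rho T})$.

We now compute $I$ term by term. By Lemma \ref{lengths}(1), a class which contributes for one value of $y$ satisfies $|\ell-T|\leq2$ for all $|y|\leq t^{1/4}$. As $\delta<1$, there are $O(e^T)=O(t^{K_1})$ such classes. Fix one of them, and let ${\mathfrak a}(\tau)=\varphi(\ell-T)n(\gamma)^{-1}|1-\mu|^{-2}$. Its term in $S_{\tau^\circ+y/t}(t,T)$ is
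$$e^{-it\ell(\tau^\circ)}\,e^{-iy\cdot\nabla\ell(\tau^\circ)}\,h(y),\qquad h(y)={\mathfrak a}(\tau^\circ+y/t)\,e^{-i\Theta(y)},$$
where $\Theta(y)=t\ell(\tau^\circ+y/t)-t\ell(\tau^\circ)-y\cdot\nabla\ell(\tau^\circ)$. On $\{|y|\leq t^{1/4}\}$, Lemma \ref{lengths}(1) gives
$$\nabla\Theta=O(Tt^{-3/4}),\qquad \partial^\alpha\Theta=O(Tt^{1-|\alpha|})\ \ (|\alpha|\geq2),\qquad \partial_\tau^\alpha{\mathfrak a}=O(T^{|\alpha|}).$$
Therefore $\partial^\alpha h=O((Tt^{-1/2})^{|\alpha|})$ for every $\alpha$. We replace $h$ by its Taylor polynomial $h_B$ of degree $B-1$ at $0$, and we extend the integral to $\R^{k+1}$. This costs $O((Tt^{-1/2})^B)$. The contribution of our class to $I$ becomes
$$e^{-it\ell(\tau^\circ)}\,\big(h_B(i\partial)\psi\big)\big(\nabla\ell(\tau^\circ)-\xi(\bm)\big).$$
By Lemma \ref{gap}, $\psi$ is constant near the point where it is evaluated. The last expression is thus ${\mathfrak a}(\tau^\circ)e^{-it\ell(\tau^\circ)}$ for a loop of type $\bm$, and zero for any other class. For $B$ large the errors add up to $O(1)$. A class and its inverse have the same multiplier, so
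$$I=2\sum_{\bg\in\Lambda_0^k}\frac{e^{-it\ell}\varphi(\ell-T)}{|1-\mu|^2}+O(1).$$
Finally $\ell^*=\ell+2\log|1+\mu|$ and $|\mu|=e^{-\ell}$. Replacing $\ell$ by $\ell^*$ and $|1-\mu|^2$ by $1$ changes $O(e^T)$ terms, each by $O(te^{-T})$. $\square$

\subsection{Main proof}
Since $\delta_0>\frac78$, we can choose $k$ so large that
$$\rho_k:=\frac{4\delta_0-1}{5}-\frac{2}{5k}>\max\left(\frac12,\ \frac{4\delta_0-1}{5}-\epsilon\right).$$
Theorem \ref{main} is a consequence of the following statement.

\begin{propo}\label{generic}
Let $\theta=p\pi/2q$, with $p$ odd and $q\geq1$. For all $\tau$ in a residual subset of $\T$, we have $G(\Lambda(\tau,\theta))\geq\rho_k$.
\end{propo}
\noindent
Indeed, by Baire's theorem there is a $\tau$ which works for all the angles $\pi/2q$ at once. The groups $\Lambda^{(q)}=\Lambda(\tau,\pi/2q)$ contain $\Lambda_0$, are Zariski dense and converge to the Fuchsian group $\Lambda(\tau,0)$. Their dimension is bounded in Lemma \ref{lengths}(3).

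\bigskip\noindent{\it Proof of Proposition \ref{generic}}. It is enough to show that, for each $\rho\in(\half,\rho_k)$, the set of $\tau$ with $G(\Lambda(\tau,\theta))<\rho$ is meager. The inequality $\rho<\rho_k$ can be written $1/k+\rho/2<2\delta_0-\half-2\rho$. So we can fix $\sigma\in(\rho,1)$ and $\eta\in(0,\half)$ such that
\begin{equation}\label{choice}
\nu:=\frac1k+\rho\left(\half+\eta\right)<2\delta_0-\half-2\sigma .
\end{equation}
Set $K=k/(\sigma-\rho)$ and $K_1=K+k+1$. Let ${\mathcal E}_M$ be the set of $\tau\in\T$ for which \eqref{hyp} holds. It is closed in $\T$, because $S_\tau(t,T)$ is continuous in $\tau$. By Proposition \ref{trace}, the union of the ${\mathcal E}_M$ contains every $\tau$ with $G<\rho$. We assume that some ${\mathcal E}_M$ has an interior point, and we will reach a contradiction. From now on $\tau$ is this point, and $t$ is large.

\medskip\noindent{\it Step 1: the lengths of the loops}. We only use types with $m_j\equiv q$ mod $4q$, so that $e^{-im_j\theta}=\pm i$, with a sign independent of $j$. Then
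$$u_j^{-2}=\pm iy_j,\qquad y_j:=e^{-(m_j+1/4)\tau_j}.$$
We have $J\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)J=\kappa^{-1}\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. Expanding \eqref{loop}, we find
$${\rm Tr}\,{\mathcal W}(\bg,\bm)=\pm\,\kappa^{-k}\prod_{j=1}^ku_j\,b(\gamma_j)\ \cdot\ Q_{\bg}(u_1^{-2},\ldots,u_k^{-2}),$$
where $Q_{\bg}$ is a polynomial of degree at most one in each variable, independent of $\bm$, with $Q_{\bg}(0)=1$. Its coefficients are {\it real}, and by \eqref{escape} they are bounded uniformly in $\bg$. Consequently
$$f_{\bg}(\by):=\log|Q_{\bg}(\pm i\by)|^2=\log\big(Q_{\bg}(i\by)Q_{\bg}(-i\by)\big)$$
is an {\it even} function of $\by=(y_1,\ldots,y_k)$. It vanishes at $0$, and it is smooth near $0$ with derivatives bounded uniformly in $\bg$. We have obtained
$$\ell^*=L(\bm)+x(\bg)+f_{\bg}(\by),\qquad L(\bm):=2k\tau_0+\sum_{j=1}^k(m_j+{\textstyle\frac14})\tau_j .$$

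Let $m_j^0$ be the least integer congruent to $q$ mod $4q$ such that $e^{-m_j^0\tau_j}\leq t^{-1/2-\eta}$. For a bounded integer $n\geq0$, let $\bm^n$ be the type with entries $m_j^0+4qn$, and let $\by^n$ be the corresponding value of $\by$. Then
$$L(\bm^n)=k(\half+\eta)\log t+O(1).$$
For $-1\leq U\leq K\log t$, we apply Proposition \ref{filter} with $T=U+L(\bm^n)$, which lies in $[3,K_1\log t]$. Recalling the definition of $\nu$, we get
\begin{equation}\label{twisted}
\sum_{\bg\in\Lambda_0^k}e^{-itx(\bg)}H_{\bg}(\by^n)=O\left(t^{k\nu}e^{\rho U}\right),
\end{equation}
where $H_{\bg}(\by):=e^{-itf_{\bg}(\by)}\varphi(x(\bg)+f_{\bg}(\by)-U)$ does not depend on $n$.

\medskip\noindent{\it Step 2: extrapolation to $\by=0$}. Since $f_{\bg}$ is even, $t\nabla f_{\bg}=O(t^{1/2})$ on the ball $\{|\by|\leq t^{-1/2}\}$. Its higher derivatives, multiplied by $t$, are $O(t)$. On this ball we therefore have
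$$\partial^\alpha H_{\bg}=O(t^{|\alpha|/2})$$
for all $\alpha$. This is where the purely imaginary multiplier is used. As $|\by^n|=O(t^{-1/2-\eta})$, the value $H_{\bg}(\by^n)$ agrees with that of the Taylor polynomial of degree $B-1$ at the origin, up to $O(t^{-\eta B})$. We fix $B>K/\eta$.

We remove the non-constant terms of this polynomial by Richardson extrapolation. For a multi-index $\alpha$ we have $(\by^n)^\alpha=(\by^0)^\alpha\lambda_\alpha^n$, with $\lambda_\alpha=\exp(-4q\sum_j\alpha_j\tau_j)$. Define numbers $c_n$, independent of $t$, by
$$\sum_nc_nz^n=\prod_{0<|\alpha|<B}\frac{z-\lambda_\alpha}{1-\lambda_\alpha}.$$
Then $\sum c_n=1$, and $\sum c_n(\by^n)^\alpha=0$ for $0<|\alpha|<B$. Hence
$$\sum_nc_nH_{\bg}(\by^n)=\varphi(x(\bg)-U)+O(t^{-\eta B}).$$
Only the $\bg$ with $x(\bg)\leq U+2$ contribute. Since $D(1)<\infty$, their number is $O(e^U)=O(t^K)$. Combining the estimates \eqref{twisted} with the coefficients $c_n$, we obtain
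\begin{equation}\label{clean}
\Sigma_k(t,U)=O\left(t^{k\nu}e^{\rho U}\right),\qquad -1\leq U\leq K\log t .
\end{equation}
For $U<-1$ the sum $\Sigma_k(t,U)$ is zero.

\medskip\noindent{\it Step 3: back to the Dirichlet series}. Let $s=\sigma+it$ and $U_0=K\log t$. Integrating \eqref{mellin}, we have
$$\int_{-\infty}^{U_0}\Sigma_k(t,U)e^{-\sigma U}dU=\frac1{2i\pi}\int_{\Re(w)=2}D(w)^k\,\Phi(w-it)\,\frac{e^{(w-s)U_0}}{w-s}\,dw .$$
As $\sigma>\rho$, the left side is $O(t^{k\nu})$ by \eqref{clean}. On the right side we move the contour to ${\mathcal C}(\rho,1)$, using Lemma \ref{apriori}. We cross one pole, at $w=s$, with residue $D(s)^k\Phi(\sigma)$. The two half-lines contribute
$$O\left(t^{k/2}e^{-(\sigma-\rho)U_0}\right)=O(t^{-k/2}).$$
The bounded part of the contour contributes $O(1)$, because of the rapid decay of $\Phi$. Since $\Phi(\sigma)>0$, we conclude that
$$D(\sigma+it)=O(t^\nu)\qquad\textrm{as } t\rightarrow+\infty .$$
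The same bound holds for negative $t$ by complex conjugation. Proposition \ref{growth} now contradicts \eqref{choice}. $\square$

\bigskip
We close this section with two remarks. First, the angles $p\pi/2q$ with $p$ odd are dense in $\R$. The set of pairs $(\tau,\theta)$ satisfying \eqref{hyp} is closed, and the proof above shows that it has empty interior. Thus $G\geq\rho_k$ also holds on a residual subset of $\T\times\R$. Second, if our groups act on $\HH^n\supset\HH^3$ in the standard way, their zeta function is multiplied by shifts $Z_\Lambda(s+j)$ with $j\geq1$. These do not vanish for $\Re(s)>0$. Conjecture \ref{conj} therefore fails in every dimension $n\geq3$.

\section{The error term in the lattice counting problem}
We deduce Theorem \ref{lattice} by the method of \cite[\S4]{JN}. Let $\Lambda=\Lambda^{(q)}$, and let $R(s;z,z')$ be the kernel of the resolvent, lifted to $\HH^3\times\HH^3$.

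If $\zeta$ is a resonance, the leading coefficient $A_\zeta(z,z')$ in the Laurent expansion of this kernel at $\zeta$ is not identically zero. It is annihilated by $\Delta-\zeta(2-\zeta)$ in each variable, so it is real-analytic by elliptic regularity. Its zero set therefore has measure zero. Let ${\mathcal G}$ be the set of pairs $(z,z')$ such that $z\notin\Lambda z'$ and $A_\zeta(z,z')\neq0$ for all $\zeta$. There are countably many resonances, so ${\mathcal G}$ has full measure. For $(z,z')\in{\mathcal G}$, every resonance is a pole of $s\mapsto R(s;z,z')$.

Fix such a pair and write $d_\gamma={\rm d}(z,\gamma z')$. For $\Re(s)>1$,
$$R(s;z,z')=\sum_{\gamma\in\Lambda}\frac{e^{-(s-1)d_\gamma}}{4\pi\sinh d_\gamma}=\frac{s}{2\pi}\int_0^\infty e^{-sT}N(T;z,z')\,dT+\frac1{2\pi}\sum_{\gamma\in\Lambda}\frac{e^{-(s+2)d_\gamma}}{1-e^{-2d_\gamma}} .$$
The last series is holomorphic in $\{\Re(s)>\delta-2\}$. Suppose that
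$$N(T;z,z')=\sum_jQ_j(T)e^{\delta_jT}+O(e^{\rho T})$$
for some $\rho<\frac{4\delta_0-1}{5}-\epsilon$. We may assume $\rho>\delta-2$: increasing $\rho$ does no harm, and the case to consider is $\rho<G(\Lambda)$, where $G(\Lambda)\geq\rho_k>\half$. The integral is then the sum of a rational function of $s$ and a function holomorphic in $\{\Re(s)>\rho\}$. So $R(s;z,z')$ has finitely many poles in this half-plane, and $G(\Lambda)\leq\rho$. This contradicts Theorem \ref{main}. $\square$

\end{document}
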